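# Minkowski's conjecture for real cyclotomic fields and for abelian fields of prime conductor or prime degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Minkowski's conjecture $M(K)\le 2^{-n}\sqrt{D_K}$ for every real abelian field of prime conductor or prime degree, and for every field $\mathbb Q(\zeta_m+\zeta_m^{-1})$. We also prove it for all real cyclic fields whose degree lies in a set of positive lower density. For the cyclotomic case we bound the second moment of an arbitrary stable lattice. This also gives the constant $0.5978^n$ in Minkowski's problem for every lattice in every dimension.

## 1. Introduction

For $z\in\mathbb R^n$ put $N(z)=\prod|z_i|$. For a lattice $L\subset\mathbb R^n$ of covolume $\det L$, put
$$M(L)=\sup_{x\in\mathbb R^n}\ \inf_{z\in x+L}N(z).$$
Minkowski's conjecture states that $M(L)\le2^{-n}\det L$. We say that it holds for a totally real field $K$ of degree $n$ if it holds for $\mathcal O_K\subset K_{\mathbb R}=\mathbb R^n$. In that case the Euclidean minimum of $K$ satisfies $M(K)\le 2^{-n}\sqrt{D_K}$.

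Write $\mu(L)$ for the covering radius, and $Q(L)$ for the mean of $\operatorname{dist}(x,L)^2$ over $\mathbb R^n/L$. A lattice is *stable* if it has covolume $1$ and all its sublattices, of any rank, have covolume at least $1$.

### Previous results

The conjecture is known for $n\le10$, by work of Minkowski, Remak, Dyson, Skubenko, McMullen, Hans-Gill–Raka–Sehmi and Kathuria–Raka. For abelian fields of unbounded degree, the survey [BM2] records the following cases:

- $\mathbb Q(\zeta_m)^+$ with $m$ a prime power [B, BN], or with $m=4k$ and $k$ odd [BS];
- real fields of conductor $p^r$ with $r\ge2$ [BM1, BM2].

Prime conductor $p$ is left open in [BM1, §8], apart from special cases such as $p>2((p-1)/n)^2$. For fixed $n$, the bound obtained there has order $p^{n/2}$, whereas $\sqrt{D_K}=p^{(n-1)/2}$.

For general lattices, Chebotarev proved $M(L)\le2^{-n/2}\det L$ in 1934. The classical refinements gain only subexponential factors. Regev and Stephens-Davidowitz [RS] bounded $Q$ for stable lattices in terms of isotropic constants. Together with the recent preprint [O], their method gives $Q(L)\le n/e^2\approx0.1353\,n$. By (F2) and (F3) below, this gives $M(L)\le(\sqrt3/e)^n\det L$, where $\sqrt3/e\approx0.637$. I have not seen this consequence stated, but I take it as the bound to beat. A different method [LRR] gives $Q(L)\le en/(2\pi)$.

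### New results

**Theorem A.** *Minkowski's conjecture holds for:*

1. *every real abelian field of prime conductor or of prime degree;*
2. *every real cyclic field whose degree $n$ satisfies $\sum_{\ell\mid n}(6+\log\ell)/\ell\le\log3$, where $\ell$ runs over primes;*
3. *the field $\mathbb Q(\zeta_m)^+$, for every $m$.*

Together with [BM2], part 1 settles all prime-power conductors. The degrees in part 2 have positive lower density and include all powers of primes $\ell\ge11$. Parts 1 and 2 follow from a criterion that involves only conductors of characters and allows wild ramification.

**Theorem B.** *Let $K\ne\mathbb Q$ be a real abelian field of degree $n$, with Galois group $G$ and conductor $f$. Let $\mathcal H$ be a family of subgroups of $G$ such that every character of conductor less than $f$ is trivial on some $H\in\mathcal H$. Put*
$$w=\sum_{H\in\mathcal H}\frac{6+\log|H|}{|H|}.$$

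*(a) If $w\le\log3$, then $M(\mathcal O_K)\le(e^w/12)^{n/2}\sqrt{D_K}\le2^{-n}\sqrt{D_K}$.*

*(b) If $w\le0.74$, then Minkowski's conjecture holds for $KF$, for every totally real field $F$ with $\gcd(D_F,D_K)=1$.*

Theorems A(3) and B(b) use the following general bound.

**Theorem C.** *Let $\kappa=\pi/(16\sqrt e)=0.11909\ldots$. Every stable lattice $L\subset\mathbb R^n$ satisfies $Q(L)\le\kappa n$. Consequently, every lattice $L\subset\mathbb R^n$ satisfies*
$$M(L)\le(3\kappa)^{n/2}\det L<0.5978^n\det L.$$

The conjecture for arbitrary lattices, and for arbitrary real abelian fields, is not proved here.

The arithmetic input is the key idea of Zhang [Z]: Leopoldt's theorem and Gauss sums describe the trace lattice of an abelian field through the conductors of its characters. Zhang uses this to classify trace forms. We use it to find a sublattice of small covolume and to bound the covering radius. An inequality for lattices of lower rank (§2) then recovers the factor that a covering argument alone loses.

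### Standard facts

- **(F1)** Minkowski's conjecture holds for $n\le8$ [Mc, HRS].
- **(F2)** Every lattice satisfies $\mu(L)^2\le3Q(L)$ [Ma].
- **(F3)** For every full-rank lattice $L$ there is a positive diagonal matrix $a$ such that $aL$ is stable ([S], extending [SW]).
- **(F4)** The stable lattices form a compact subset of the space of covolume-one lattices. A lattice $L$ on its boundary has a primitive sublattice $0\ne L'\ne L$ such that $L'$ and the orthogonal projection $L/L'$ are stable. A lattice is a multiple of a stable lattice exactly when its canonical filtration is trivial [RS, §2].
- **(F5)** Every $k$-dimensional central section of $[-1,1]^n$ has volume at least $2^k$ [V].

## 2. Products over a coset of a lattice of lower rank

**Lemma 1.** *Let $\Lambda\subset\mathbb R^n$ be a lattice of rank $k$, with $0<k<n$, and put $d=n-k$. For every $x\in\mathbb R^n$,*
$$\inf_{z\in x+\Lambda}N(z)^2\le(\det\Lambda)^2\left(\frac{|x|^2}{d}\right)^{d}.$$

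The extreme-point argument below is in the spirit of Chalk's and Macbeath's work on full-rank lattices. The concave determinant function was suggested by Wipf and Rao's analysis of sparse Bayesian learning.

*Proof.* We may assume $N(x)\neq0$. After changing signs of coordinates, all $x_i$ are positive. Let the columns of $B$ be an orthonormal basis of $\Lambda^\perp$. By Cauchy–Binet,
$$P(y):=\det\bigl(B^{\mathsf T}\operatorname{diag}(y)B\bigr)=\sum_{|S|=d}\pi_S\prod_{i\in S}y_i,$$
where the $\pi_S$ are the squared maximal minors of $B$. With quotients and powers of vectors taken coordinatewise, define on the open positive orthant
$$\phi(z)=\bigl(P(z/x)^{1/d}\,\langle x,z\rangle\bigr)^{1/2}.$$
The function $P^{1/d}$ is concave by Minkowski's determinant inequality. So $\phi$ is positive and concave, and $\phi(x)=|x|$.

Fix $\varepsilon>0$. On the points of $x+\Lambda$ in the open positive orthant, the function $\phi(z)+\varepsilon\sum z_i$ has a finite nonempty set of minimizers. Let $z$ be one of largest Euclidean length.

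No nonzero $v\in\Lambda$ has $|v_i|<z_i$ for all $i$. Otherwise concavity would make both $z\pm v$ minimizers, and one of them is longer than $z$.

Thus $\operatorname{diag}(z)^{-1}\Lambda$ has no nonzero point in $(-1,1)^n$. By (F5) and Minkowski's convex body theorem, its covolume is at least $1$. Complementary minors of an orthogonal matrix agree up to sign, so this says
$$1\le(\det\Lambda)^2\sum_{|S|=d}\pi_S\prod_{i\notin S}z_i^{-2}.$$
Equivalently, $N(z)^2\le(\det\Lambda)^2P(z^2)$.

For $|S|=d$, the AM–GM inequality gives $\prod_{i\in S}x_iz_i\le(\langle x,z\rangle/d)^d$. Hence
$$P(z^2)\le P(z/x)\,(\langle x,z\rangle/d)^d=(\phi(z)^2/d)^d.$$
Finally, $\phi(z)\le|x|+\varepsilon\sum x_i$. Let $\varepsilon\to0$. ∎

## 3. The conductor criterion

We prove Theorem B. Part (b) uses Theorem C, whose proof in §4 is independent of this section. Assume $w\le\log 3$, and put
$$s=\sum_{H\in\mathcal H}\frac1{|H|},\qquad s'=\sum_{H\in\mathcal H}\frac{\log|H|}{|H|}.$$
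Then $w=6s+s'$. The trivial character forces $\mathcal H\neq\emptyset$, so $1/n\le s<1/5$.

### Step 1. The wild primes

At most $sn$ characters have conductor less than $f$. If $p^2\mid f$, then $\operatorname{Gal}(\mathbb Q(\zeta_f)/\mathbb Q(\zeta_{f/p}))$ has order $p$ and acts nontrivially on $K$. Every character of conductor $f$ is nontrivial on each of these groups. Since their orders are distinct primes,
$$\prod_{p^2\mid f}(1-1/p)\ge1-s.$$
In particular $4\nmid f$, so $f$ is odd.

Let $m$ range over the divisors of $f$ that are divisible by every prime factor of $f$. Let $K_m=K\cap\mathbb Q(\zeta_m)$, with Galois group $G_m$ and degree $d_m$. The group $\operatorname{Gal}(\mathbb Q(\zeta_f)/\mathbb Q(\zeta_m))$ is cyclic of order $f/m$. It injects into $G$, because its subgroups of prime order do. Therefore
$$d_m=\frac{nm}f,\qquad \sum_md_m\le n\prod_{p^2\mid f}(1-1/p)^{-1}\le\frac n{1-s}.\tag{1}$$

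### Step 2. The trace lattice

Let $\eta_m=\operatorname{Tr}_{\mathbb Q(\zeta_m)/K_m}\zeta_m$. Define the $G$-equivariant map
$$T_m:\mathbb R^{G_m}\to K_{\mathbb R},\qquad c\mapsto\sum_gc_g\,g\eta_m.$$
The Leopoldt–Lettl theorem ([Le]; see [Z, Theorem 5.2]) states that
$$\mathcal O_K=\bigoplus_mT_m(\mathbb Z^{G_m}).$$

Let $\Phi_m$ be the set of characters $\chi$ of $G$ whose conductor $f_\chi$ divides $m$, with $m/f_\chi$ squarefree and prime to $f_\chi$. These sets partition the characters of $G$.

For a character $\chi$ of $G_m$, the resolvent $\sum_{g\in G_m}\bar\chi(g)g\eta_m$ is a Gauss sum modulo $m$. Its squared absolute value is $f_\chi$ if $\chi\in\Phi_m$, and $0$ otherwise [Z, §6]. Parseval's identity gives
$$|T_mc|^2=\frac n{d_m^2}\sum_{\chi\in\Phi_m}f_\chi\Bigl|\sum_gc_g\chi(g)\Bigr|^2.\tag{2}$$
By (1) and (2), $\|T_m\|^2\le nm/d_m=f$. The images of the $T_m$ are mutually orthogonal, since they involve disjoint sets of characters.

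### Step 3. A sublattice of small covolume

Let $V=\sum_{H\in\mathcal H}K_{\mathbb R}^H$ and $V'=\sum_{H\in\mathcal H}(\mathbb R^G)^H$. These are rational subspaces of the same dimension $k$, with $1\le k\le sn$.

Every character occurring in $V^\perp$ has conductor $f$. So $T_m$ has image in $V$ when $m<f$. The map $T_f$ sends $V'$ into $V$, and by (2) it maps $V'^\perp$ onto $V^\perp$ as a similarity of ratio $\sqrt f$. The projection of $\mathcal O_K$ to $V^\perp$ therefore has covolume
$$f^{(n-k)/2}/\det(\mathbb Z^G\cap V').$$

The space $V'$ has a basis consisting of indicator vectors of cosets of members of $\mathcal H$. Hadamard's inequality gives
$$\det(\mathbb Z^G\cap V')^2\le\prod_{H}|H|^{n/|H|}=e^{ns'}.$$
Hence
$$\det(\mathcal O_K\cap V)^2\le D_K\,f^{-(n-k)}e^{ns'}.\tag{3}$$

### Step 4. A short representative of each coset

For (a), take $L=\mathbb Z$, $r=1$ and $q=1/12$. For (b), take $L=a\mathcal O_F$ stable, using (F3), with $r=[F:\mathbb Q]$ and $q=\kappa$. In both cases
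$$\det L=1,\qquad Q(L)\le qr,\qquad \mu(L)^2\le3qr.$$

Let $\Gamma=\mathcal O_K\otimes L\subset\mathbb R^{nr}$, so that $(\det\Gamma)^2=D_K^r$. In case (b) we have $\mathcal O_{KF}=\mathcal O_K\otimes\mathcal O_F$. Since $M/\det$ is invariant under diagonal maps, it suffices in both cases to bound $M(\Gamma)/\det\Gamma$.

Write a given point of $\mathbb R^{nr}$ as $\sum_{m,g}g\eta_m\otimes c_{m,g}$, with $c_{m,g}\in\mathbb R^r$. For $t\in\mathbb R^r/L$, let $e_{m,g}$ be a shortest vector of $c_{m,g}+t+L$. Averaging over $t$ and using (1), we find $t$ with
$$\sum_{m,g}|e_{m,g}|^2\le \frac{qrn}{1-s}.$$

Each $\sum_gg\eta_m$ is rational. So the given point is congruent to $\sum g\eta_m\otimes e_{m,g}$ modulo $\Gamma+1\otimes\mathbb R^r$. Step 2 bounds the component of this vector orthogonal to $1\otimes\mathbb R^r$. The component along $1\otimes\mathbb R^r$ can be reduced modulo $1\otimes L$. Thus every coset of $\Gamma$ contains a point $x$ with
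$$|x|^2\le\frac{fqrn}{1-s}+3qrn\le fqrn\,\frac{1+3s/2}{1-s}.\tag{4}$$
The last inequality uses $f>2n\ge2/s$.

### Step 5. Conclusion

Apply Lemma 1 to $x$ and $(\mathcal O_K\cap V)\otimes L$. The corank is $(n-k)r\ge(1-s)nr$. The powers of $f$ in (3) and (4) cancel, leaving
$$\frac{M(\Gamma)^2}{(\det\Gamma)^2}\le e^{nrs'}\,b^{(n-k)r},\qquad b=\frac{q(1+3s/2)}{(1-s)^2}<1.$$
Since $-(1-s)\log(1-s)\le s$ and $\log(1/q)<5/2$,
$$\frac1{nr}\log\frac{M(\Gamma)^2}{(\det\Gamma)^2}\le s'+(1-s)\log b\le s'+\log q+\Bigl(\frac52+\frac32+2\Bigr)s=\log q+w.$$
This proves (a). It also proves (b), because $\kappa e^{0.74}<1/4$. ∎

### Proof of Theorem A(1) and A(2)

If the conductor or the degree is prime, every nontrivial character has conductor $f$. Take $\mathcal H=\{G\}$. Then $w=(6+\log n)/n<\log3$ for $n\ge8$, and (F1) covers the smaller degrees.

If $G$ is cyclic, take for $\mathcal H$ its subgroups of prime order. A character that is nontrivial on all of them is faithful, so it has conductor $f$. This proves A(2). ∎

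For the density claim, consider the integers $n\equiv1\pmod{\prod_{\ell\le y}\ell}$. On this progression the sum in A(2) has mean value $\sum_{\ell>y}(6+\log\ell)/\ell^2$. This is less than $\log 3$ for large $y$, and Markov's inequality gives positive lower density.

## 4. The second moment of a stable lattice

We apply a maximum principle to the entropy of the heat kernel on $\mathbb R^n/L$. The induction through the boundary of the stable set follows [RS]. Combining Fisher information with a spectral estimate is in the spirit of Ball and Nguyen's work on entropy jumps. The last step follows Otto and Villani's transport argument.

### 4.1. An inequality for the periodized Gaussian

Let $X$ be a standard Gaussian vector in $\mathbb R^n$. Let $u$ be the periodization of its density over a full-rank lattice, and put $\rho=-\nabla\log u$. This vector field is smooth, periodic and odd. All expectations below are evaluated at $X$.

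Integration by parts, on $\mathbb R^n$ and on the torus, gives
$$\mathbb E[X_ah]=\mathbb E[\partial_ah]=\mathbb E[\rho_ah]\quad\text{for every smooth periodic }h.\tag{5}$$

**Lemma 2.** *If $\mathbb E[\rho\rho^{\mathsf T}]=r^2I$ with $0<r<1$, then, in the Hilbert–Schmidt norm,*
$$\mathbb E|\nabla\rho|^2>n\bigl(r^2+4r^2(1-r)\bigr).$$

*Proof.* Put $j=r^2$, and let $\rho^{(k)}$ be the Hermite component of $\rho$ of degree $k$. By (5) and oddness,
$$\rho=jX+\rho^{(3)}+\rho^{(5)}+\cdots.$$
The covariance matrices of $\rho^{(3)},\rho^{(5)},\dots$ therefore sum to $j(1-j)I$. Write
$$\mathbb E|\rho^{(2i+3)}|^2=nj(1-j)p_i,\qquad \sum_{i\ge0}p_i=1,\qquad \nu=\sum_{i\ge0}ip_i.$$
Since $\mathbb E|\nabla\rho^{(k)}|^2=k\,\mathbb E|\rho^{(k)}|^2$, we have
$$\mathbb E|\nabla\rho|^2=n\bigl(j+2(1+\nu)j(1-j)\bigr).$$
So we must prove that $\nu>\nu_0:=(1-r)/(1+r)$.

The tensor $T_{abcd}=\mathbb E[\partial_a\partial_b\partial_c\rho_d]$ is fully symmetric, because $\rho$ is a gradient. It is the coefficient tensor of $\rho^{(3)}$, so
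$$\Bigl(\sum_{b,c,d}T_{abcd}T_{a'bcd}\Bigr)_{a,a'}=6\operatorname{Cov}(\rho^{(3)})\preceq6j(1-j)I,\qquad |T|^2=6nj(1-j)p_0.\tag{6}$$

Apply (5) to $h=\partial_b\partial_c\rho_d$. Orthogonality of Hermite components gives
$$(1-j)T_{abcd}=\sum_{k\ge3}\mathbb E\bigl[\rho_a^{(k)}\,\partial_b\partial_c\rho_d^{(k+2)}\bigr].$$
Multiply by $T_{abcd}$ and sum over all indices. By Cauchy–Schwarz and (6),
$$(1-j)|T|^2\le\sum_{k\ge3}\Bigl(6j(1-j)\,\mathbb E|\rho^{(k)}|^2\Bigr)^{1/2}\Bigl((k+1)(k+2)\,\mathbb E|\rho^{(k+2)}|^2\Bigr)^{1/2}.$$
Dividing by $nj(1-j)$ gives
$$6(1-j)p_0\le\sqrt{6j(1-j)}\ \sum_{i\ge0}\sqrt{(2i+4)(2i+5)p_ip_{i+1}}.$$
Now $(2i+4)(2i+5)\le4(i+5)(i+1)$. By Cauchy–Schwarz, the last sum is at most $2\sqrt{(\nu+5)\nu}$. Therefore
$$6(1-j)p_0^2\le4j\,\nu(\nu+5).\tag{7}$$

Suppose $\nu\le\nu_0$. Then $p_0\ge1-\nu\ge2r/(1+r)$, so the left side of (7) is at least $24j\nu_0$. The right side is less than $24j\nu_0$, because $0<\nu_0<1$. This is a contradiction. ∎

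### 4.2. Entropy comparison

Let $\det L=1$. Let $u_t$ be the density of $N(0,tI)$ modulo $L$, and put
$$h_L(t)=\int_{\mathbb R^n/L}u_t\log u_t\ \ge0.$$
Define $h_L(\Sigma)$ in the same way for a general covariance matrix $\Sigma$.

Let $J_t=\int u_t\,\nabla\log u_t\,(\nabla\log u_t)^{\mathsf T}$. The de Bruijn and Bakry–Émery identities on a flat torus are
$$\frac{d}{d\varepsilon}\Big|_{0}h_L(tI+\varepsilon A)=-\tfrac12\operatorname{tr}(AJ_t),\qquad h_L''(t)=\tfrac12\int u_t\,|\nabla^2\log u_t|^2.\tag{8}$$

Set
$$\tau=\frac1{2\pi\sqrt e},\qquad r(t)=\frac1{1+t^2/\tau^2},\qquad U(t)=\frac14\Bigl(\log\bigl(1+\tau^2/t^2\bigr)-r(t)\Bigr).$$
Differentiation gives
$$-2tU'=r^2,\qquad 2t^2U''=r^2+4r^2(1-r).\tag{9}$$
Also $U(t)=-\frac12\log(2\pi et)+o(1)$ as $t\to0$, and $U(t)=O(t^{-4})$ as $t\to\infty$.

**Proposition 3.** *If $L\subset\mathbb R^n$ is stable, then $h_L(t)\le nU(t)$ for all $t>0$.*

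*Proof.* We first show that $h_L-nU\to0$ at both ends of $(0,\infty)$, uniformly over stable $L$.

As $t\to\infty$, $h_L(t)$ decreases to $0$. The convergence is uniform by compactness and Dini's theorem. For small $t$, write, with $Y\sim N(0,tI)$,
$$h_L(t)+\frac n2\log(2\pi et)=\mathbb E\log\Bigl(1+\sum_{v\in L\setminus0}e^{-(|v|^2+2\langle v,Y\rangle)/(2t)}\Bigr).$$
Since $\log(1+\sum a_v)\le\sum\sqrt{a_v}$, the right side lies between $0$ and $\sum_{v\ne0}e^{-|v|^2/(8t)}$. This tends to $0$ uniformly, because distinct points of $L$ are at distance at least $1$.

Now take the least $n$ for which the proposition fails. Then $h_L(t)-nU(t)$ attains a positive maximum at some pair $(L,t)$.

Suppose that $L$ is on the boundary of the stable set, and take $L'$ as in (F4). Condition the Gaussian modulo $L$ on its image in the torus of $L/L'$. The conditional law is a mixture of translates of the Gaussian modulo $L'$. The chain rule and convexity of relative entropy give
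$$h_L(t)\le h_{L'}(t)+h_{L/L'}(t)\le nU(t),$$
a contradiction.

So $L$ is an interior point. By a linear change of variables, the function
$$\Sigma\mapsto h_L(\Sigma)-nU\bigl((\det\Sigma)^{1/n}\bigr)$$
has a local maximum at $tI$. By (8) and (9),
$$tJ_t=r^2I,\qquad t^2\int u_t|\nabla^2\log u_t|^2\le n\bigl(r^2+4r^2(1-r)\bigr).$$
This contradicts Lemma 2 for the lattice $t^{-1/2}L$. ∎

### 4.3. Proof of Theorem C

Let $L$ be stable. Put $\mathcal I(t)=\operatorname{tr}J_t=-2h_L'(t)$ and $S(t)=\int\operatorname{dist}(x,L)^2u_t$. Then $S(0^+)=0$ and $S(\infty)=Q(L)$. The heat equation and Cauchy–Schwarz give
$$S'\le\int\operatorname{dist}(x,L)\,|\nabla u_t|\le\sqrt{S\,\mathcal I}.$$
Hence $\sqrt{Q(L)}\le\frac12\int_0^\infty\sqrt{\mathcal I}\,dt$.

Let $\omega(t)=r(t)/\sqrt t$. This function is decreasing, and $\omega^2=-2U'$. Integration by parts and Proposition 3 give
$$\int_0^\infty\frac{\mathcal I-n\omega^2}{\omega}\,dt=2\int_0^\infty(h_L-nU)\,(1/\omega)'\,dt\le0.$$
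The boundary terms vanish. At $0$, both $h_L-nU$ and $1/\omega$ tend to $0$. At infinity, they are $O(t^{-4})$ and $O(t^{5/2})$ respectively.

Thus $\int\mathcal I/\omega\le n\int\omega$, and Cauchy–Schwarz gives
$$\int_0^\infty\sqrt{\mathcal I}\,dt\le\sqrt n\int_0^\infty\omega\,dt=\sqrt{n\tau}\int_0^\infty\frac{dy}{\sqrt y\,(1+y^2)}=\pi\sqrt{n\tau/2}.$$
Therefore $Q(L)\le n\pi^2\tau/8=\kappa n$.

By (F2) and AM–GM, $M(L)\le(\mu(L)^2/n)^{n/2}\le(3\kappa)^{n/2}$. The bound for all lattices follows from (F3). ∎

## 5. Real cyclotomic fields

We prove Theorem A(3). Take $m\not\equiv2\pmod4$. By [B, BN] and (F1), we may assume that $m$ is not a prime power and that $\varphi(m)/2>8$.

Give $R_m=\mathbb Z[\zeta_m]$ the quadratic form $\|x\|^2=\operatorname{Tr}(x\bar x)/\varphi(m)$. Let $R_m^\pm=\{x\in R_m:\bar x=\pm x\}$. Put $\theta_p=p^{1/(p-1)}$, so that $\mathbb Q(\zeta_m)$ has root discriminant $\delta_m=m/\prod_{p\mid m}\theta_p$. For any conductor $m$, define
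$$c(m)=\mu(R_m)^2/\delta_m,\qquad c^\pm(m)=\mu(R_m^\pm)^2/\delta_m.$$

Since our $m$ is not a prime power, $\mathbb Q(\zeta_m)/\mathbb Q(\zeta_m)^+$ is unramified at all finite primes. The two fields therefore have the same root discriminant. By AM–GM, it suffices to show that $c^+(m)\le1/4$.

### Reduction to odd squarefree conductor

Let $m_0$ be the product of the odd primes dividing $m$, and put $s=\varphi(m)/\varphi(m_0)$. Then $\delta_m=s\delta_{m_0}$.

The lattice $R_m$ is the orthogonal sum of the lattices $\xi R_{m_0}$, where $\xi$ runs over the roots of unity of $R_m$ modulo those of $R_{m_0}$. These classes form a cyclic group of order $s$, on which conjugation acts by inversion. So $R_m^+$ is the orthogonal sum of:

- $R_{m_0}^+$;
- $iR_{m_0}^-$, if $s$ is even;
- one copy of $\sqrt2\,R_{m_0}$ for each pair of distinct inverse classes.

Put $\epsilon=1$ for even $s$ and $\epsilon=0$ for odd $s$. Then
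$$c^+(m)=\frac{c^+(m_0)+\epsilon\,c^-(m_0)+(s-1-\epsilon)\,c(m_0)}s.\tag{10}$$

### Four estimates

Let $p$ be an odd prime not dividing $k$. Then $R_{pk}=R_p\otimes R_k$. For $x_j\in R_k\otimes\mathbb R$ with mean $x_*$,
$$\Bigl\|\sum_{j\bmod p}\zeta_p^jx_j\Bigr\|^2=\frac p{p-1}\sum_j\|x_j-x_*\|^2\le\frac p{p-1}\sum_j\|x_j\|^2.\tag{11}$$
Put $\lambda_p=\theta_p\,p/(p-1)$. Both $\theta_p$ and $\lambda_p$ decrease with $p$.

**(i)** *We have $c(pk)\le\lambda_p\kappa$.*

Multiplication by $\zeta_k$ is an isometry of $R_k$, so it preserves the canonical filtration. It acts irreducibly on $R_k\otimes\mathbb Q$, so that filtration is trivial. Since $(\det R_k)^{2/\varphi(k)}=\delta_k/\varphi(k)$, Theorem C gives $Q(R_k)\le\kappa\delta_k$.

Adding a common vector to all the $x_j$ does not change $\sum\zeta_p^jx_j$. Choose this vector uniformly modulo $R_k$, and then reduce each $x_j$ modulo $R_k$. By (11), $\mu(R_{pk})^2\le\frac{p^2}{p-1}Q(R_k)$, which proves (i).

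**(ii)** *If $k\geq3$, then $c(pk)$ and $c^\pm(pk)$ are at most $\theta_p\,c(k)$.*

Use the basis $\zeta_p,\dots,\zeta_p^{p-1}$ of $R_p$. The lattice $R_{pk}^\pm$ is defined by $x_{-j}=\pm\bar x_j$. Reduce the $x_j$ modulo $R_k$, respecting this relation where it applies. By (11), all three squared covering radii are at most $p\,\mu(R_k)^2$.

**(iii)** *We have $c(p)=\theta_p(p+1)/(12p)$, and $c(3p)\le\frac7{4\sqrt3}\,c(p)$ for $p>3$.*

By (11), $R_p$ is $\sqrt{p/(p-1)}\,A_{p-1}^*$. The first formula follows from $\mu(A_{p-1}^*)^2=(p^2-1)/(12p)$ [CS, Ch. 4, §6.6].

The squared Gram–Schmidt lengths of $R_3$ are $1$ and $3/4$. Successive rounding gives $\mu(R_{3p})^2\le\frac74\mu(R_p)^2$, and $\delta_3=\sqrt3$.

**(iv)** *We have $c^-(p)=\theta_p/4$, and both $c(p)$ and $c^+(p)$ are at most $\lambda_p/12$.*

The lattice $R_p^-$ has the orthogonal basis $\zeta_p^j-\zeta_p^{-j}$, for $1\le j\le(p-1)/2$. Hence $\mu(R_p^-)^2=p/4$. The other bounds follow from the common-shift argument in (i), with $Q(\mathbb Z)=1/12$. That rounding preserves the relation $x_{-j}=x_j$.

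### The cases

Suppose first that $m_0$ has at least two prime factors, and let $p>q$ be the two largest. By (ii) and (10), $c^+(m)\le\theta_q\,c(m_0/q)$. Estimates (i) and (iii) give the following bounds.

| Case | Upper bound for $c^+(m)$ |
|---|---|
| $q\ge7$ | $\theta_7\lambda_{11}\kappa<0.231$ |
| $q=5$ | $\theta_5\cdot\frac7{4\sqrt3}\,c(7)<0.200$ |
| $q=3,\ p\ge7$ | $\theta_3\,c(7)<0.229$ |

This leaves $m_0=15$. Here (ii) and (iii) give $c^\pm(15)<0.26$ and $c(15)<0.152$. The degree is $4s>8$, so $s\geq3$ and $c(15)$ has weight at least $1/2$ in (10). Hence $c^+(m)<0.206$.

Finally, suppose that $m_0=p$ is prime. Then $4\mid m$ and $s$ is even. By (iv) and (10),
$$c^+(m)\le\frac{\theta_p}{4s}+\Bigl(1-\frac1s\Bigr)\frac{\lambda_p}{12}.$$
The right side decreases in both $p$ and $s$. At $(p,s)=(7,2)$, $(5,4)$ and $(3,8)$ it is less than $0.241$, $0.211$ and $0.244$ respectively. These three bounds cover every case in which the degree $s(p-1)/2$ exceeds $8$. ∎
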